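\documentclass[11pt,reqno]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb,mathtools,microtype}
\usepackage[colorlinks]{hyperref}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\oM}{\overline{M}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\CY}{\mathrm{CY}}
\newcommand{\KSBA}{\mathrm{KSBA}}
\newcommand{\klt}{\mathrm{klt}}
\newcommand{\all}{\mathrm{all}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\WP}{\mathrm{WP}}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\Der}{Der}
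\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title[Singularities of moduli of Calabi--Yau pairs]{Log canonical singularities of moduli spaces of boundary polarized Calabi--Yau pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the normalized K-moduli, Calabi--Yau, and KSBA compactifications of any component of the moduli space of klt boundary polarized CY surface pairs are crepant generalized log canonical pairs. If the component has dimension $N$, their log canonical class is $N+1$ times the Hodge class, and their non-klt locus is exactly the locus of non-klt pairs. In particular, these spaces are Du Bois, and high powers of the Hodge line bundle satisfy an effective vanishing theorem. In higher dimensions, we prove the same structure theorem for generically reduced components, except that the boundary divisor may have negative coefficients where the moduli space of klt pairs is cuspidal.
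\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Moduli spaces of higher dimensional varieties can be arbitrarily singular \cite{Vak06}. Those of abelian varieties and K3 surfaces behave much better. Their Baily--Borel compactifications \cite{BB66} are log canonical pairs whose log canonical class is a multiple of the Hodge class, and their toroidal compactifications are crepant models of these pairs \cite{Mum77,Ale96}. Modular compactifications fit into the same picture. Alexeev and Engel showed that natural KSBA compactifications of the moduli of K3 surfaces have semitoroidal normalizations \cite{AE23}, and Odaka characterized semitoroidal compactifications as log minimal models \cite{Oda22}. All of these results rely on a Hermitian symmetric domain.

This paper establishes a version of this picture when no such domain is available. A \emph{boundary polarized CY pair}, in the sense of \cite{ABB}, is a projective slc pair $(X,D)$ with $D$ ample and $K_X+D\sim_\bQ0$. Perturbing $D$ downward or upward gives two compactifications $M^\K$ and $M^\KSBA$ of the moduli space of klt pairs of this kind. For surfaces, Blum and Liu \cite{BL24} joined them by morphisms
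\[
M^\K\longrightarrow M^\CY\longleftarrow M^\KSBA
\]
to a projective moduli space on which the Hodge line bundle $\la$ is ample, and they proposed $M^\CY$ as a counterpart of the Baily--Borel compactification. In every dimension, the semiampleness theorem of Bakker, Filipazzi, Mauri, and Tsimerman \cite{BFMT} provides such a diagram after normalization; see also \cite{HLS}.

These constructions do not determine the singularities or the canonical classes of the moduli spaces. Deformation theory settles some cases. For instance, Hacking's stack of plane curves of degree $d$ is smooth when $3\nmid d$ \cite{Hac04}. In general, however, the boundary of $M^\KSBA$ contains surfaces with degenerate cusps, whose deformations can be obstructed, and one point of $M^\CY$ can represent an unbounded set of pairs. Odaka \cite{Oda21} proved that certain modular compactifications for K-trivial varieties are log minimal, but log canonicity is among his hypotheses.

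\subsection{Main result}

Let $\cM$ be an irreducible component of the moduli stack of boundary polarized CY pairs whose general member is klt, and let $N$ be its dimension. We write
\begin{equation}\label{e:wall}
\oM^\K\longrightarrow \oM^\CY\longleftarrow \oM^\KSBA
\end{equation}
for the three normalized moduli spaces. Each has a \emph{boundary} $\partial$, which is the image of the locus of non-klt pairs, with its reduced structure. See Section \ref{ss:moduli} for the definitions.

\begin{thm}\label{t:main}
Suppose that $\cM$ parametrizes surface pairs. Then each space $\oM$ in \eqref{e:wall} carries a generalized log canonical pair $(\oM,\Delta,P)$ with the following properties.
\begin{enumerate}
\item We have $K_{\oM}+\Delta+P\sim_\bQ(N+1)\la$, and the morphisms in \eqref{e:wall} are crepant. Thus $\oM^\CY$ is the log canonical model of both $\oM^\K$ and $\oM^\KSBA$.
\item The non-klt locus of $(\oM,\Delta,P)$ equals $\partial$.
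\end{enumerate}
\end{thm}

In other words, the moduli space is log canonical, and it is klt at a point if and only if the corresponding pairs are klt. The divisor $\Delta$ records where the period map degenerates, and the nef part $P$ is the determinant of the second step of a Hodge filtration. By (2), every divisor contained in $\partial$ has coefficient one in $\Delta$. This is the property that semitoroidal compactifications have in the classical setting.

\begin{cor}\label{c:main}
In the setting of Theorem \ref{t:main}, the following hold.
\begin{enumerate}
\item The three spaces in \eqref{e:wall} and their boundaries have Du Bois singularities.
\item If $L$ is a line bundle on $\oM^\CY$ with $L\equiv k\la$ and $k>N+1$, then
\[
H^i(\oM^\CY,L)=H^i(\oM^\CY,L\otimes\cI_\partial)=0\quad\text{for all } i>0.
\]
In particular, every section of $L|_\partial$ extends to $\oM^\CY$.
\item If a boundary divisor of $\oM^\K$ or $\oM^\KSBA$ maps to a point of $\oM^\CY$, then its normalization carries a generalized lc Calabi--Yau pair.
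\end{enumerate}
\end{cor}

The extension statement in (2) corresponds to the surjectivity of Siegel's boundary operator in large weight, which is classically proved with Poincar\'e--Eisenstein series.

\subsection{Special cases}

\subsubsection{Del Pezzo pairs and plane curves}
Theorem \ref{t:main} applies to the pairs $(X,\frac1rC)$, where $X$ is a smooth del Pezzo surface and $C\in|-rK_X|$ is a smooth curve with $r\geq2$. These give the moduli spaces of \cite[Theorem 1.2]{BL24}. It also applies to the pairs $(\bP^2,\frac3dC)$ for every degree $d\geq4$. For example, the normalization of Hacking's compactification of the space of plane curves is Du Bois even when $3\mid d$.

\subsubsection{Locally symmetric varieties}
For plane quartics, the relevant variation of Hodge structure has two nonzero Hodge numbers, and so $P\equiv0$. For plane sextics, it is of K3 type, and so $P\equiv\la$. Theorem \ref{t:main}.1 then gives the proportionality constants $N+1$ and $N$ of ball quotients and of orthogonal modular varieties. For $d\geq7$, the period domain is not Hermitian symmetric.

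\subsection{Sketch of proof}

A cyclic cover of a klt pair $(X,D)$ of dimension $n$ carries a holomorphic $n$-form. This form generates a complex variation of Hodge structure $V$ with $V^{n,0}=\la$. Our main object is the vector bundle $\Lambda=\mathcal{H}om(V^{n,0},V^{n-1,1})$, extended to a log smooth alteration $Y$ of the moduli space.

The first step is to turn sections of $\Lambda$ into first order deformations. A class in $V^{n-1,1}$ gives a cocycle of vector fields with poles on a resolution. Kawamata--Viehweg vanishing shows that the poles disappear after pushing down, and this remains true along an slc degeneration. We deduce that $\Lambda$ is generically the tangent bundle, and that its sections, viewed as rational vector fields, send regular functions on $M^\K$ or $M^\KSBA$ to regular functions on $Y$ (Theorem \ref{t:tangent}). This requires no knowledge of the deformation spaces of the degenerate pairs.

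Taking the determinant of $\Lambda$ gives the canonical class formula. Since $\Lambda$ contains the logarithmic tangent bundle, the coefficients of $\Delta$ are at most one on every model. Since it preserves regular functions, they are nonnegative wherever the moduli space is normal.

The last step is to find an lc center through each point of $\partial$. The first step bounds the Weil--Petersson volume form, even after adding a K\"ahler form. A comparison of Monge--Amp\`ere equations then shows that the Hodge metric is locally bounded away from the non-klt locus. But that metric is unbounded near every point of $\partial$.

Several of these ideas have earlier forms. For Calabi--Yau manifolds, the determinant computation underlies the known formula for the Ricci curvature of the Weil--Petersson metric; see \cite{LS04}. Ambro \cite{Amb05} proved infinitesimal Torelli for klt pairs using cyclic covers. Deformations coming from Hodge classes on a resolution appear in \cite{NS95,FL}. Our use of Hodge modules is in the style of \cite{KS21}, and the Monge--Amp\`ere argument is a variant of an estimate of Di Nezza and Lu \cite{DL17}.

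\subsection{Higher dimensions}

We use that $X$ is a surface only to know that the stack of klt pairs is smooth. To state what holds in general, let $M^\klt$ be the coarse space of the klt locus of $\cM$. We call a prime divisor on its normalization \emph{cuspidal} if the normalization morphism is ramified at the generic point of the divisor. We use the same word for its birational transforms on the spaces in \eqref{e:wall}.

\begin{thm}\label{t:higher}
In any dimension, suppose that the moduli stack is reduced at the generic point of $\cM$. (This holds if the general member has $X$ smooth.) Then each space in \eqref{e:wall} carries a generalized lc sub-pair $(\oM,\Delta,P)$ satisfying (1) and (2) of Theorem \ref{t:main}, and every prime divisor with negative coefficient in $\Delta$ is cuspidal.

In particular, if $M^\klt$ is regular or nodal in codimension one, then all conclusions of Theorem \ref{t:main} and Corollary \ref{c:main} hold.
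\end{thm}

Thus log canonicity along the entire boundary follows from a condition in codimension one on the klt locus. We have not been able to exclude cuspidal divisors with negative coefficient, so in dimension at least three we do not prove log canonicity unconditionally. In all dimensions, we show only that $P$ is nef, and we do not claim that it can be replaced by an effective divisor.

\subsection{Structure of the paper}
Section \ref{s:prelim} collects background on generalized pairs, moduli, deformations, and Hodge theory. Section \ref{s:tangent} identifies $\Lambda$ with a sheaf of vector fields. Section \ref{s:canonical} proves the canonical class formula, and Section \ref{s:nklt} computes the non-klt locus. Section \ref{s:proofs} deduces the results stated above.

\section{Preliminaries}\label{s:prelim}

We work over $\bC$. We follow \cite{Kol13} for singularities of pairs and \cite{Kol23} for families of pairs.

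\subsection{Generalized pairs}

A \emph{generalized sub-pair} $(M,\Delta,P)$ consists of a normal projective variety $M$, a $\bQ$-divisor $\Delta$, and a nef $\bQ$-Cartier divisor $P'$ on a normal projective birational model $h\colon M'\to M$. We set $P=h_*P'$ and require that $K_M+\Delta+P$ is $\bQ$-Cartier \cite{BZ16}. Define $\Delta'$ by
\[
K_{M'}+\Delta'+P'=h^*(K_M+\Delta+P).
\]
We call $(M,\Delta,P)$ \emph{lc} if the sub-pair $(M',\Delta')$ is lc. Its \emph{non-klt locus} is the image of the non-klt locus of $(M',\Delta')$. It is a \emph{generalized pair} if $\Delta\geq0$. Two generalized sub-pairs are \emph{crepant} if they come from the same $(M',\Delta',P')$.

\subsection{Moduli spaces}\label{ss:moduli}

Fix a dimension $n$, a Hilbert function, an integer $I>0$, and $c\in\frac1I\bZ_{>0}$. Let $\cM^\all$ be the stack of \cite[Section 2.8]{BL24} with these invariants and with empty log Fano boundary. An object over $T$ is a flat projective morphism $X\to T$ with a K-flat relative Mumford divisor $D_1$ such that, with $D=cD_1$,
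\begin{itemize}
\item the fibers of $(X,D)\to T$ are boundary polarized CY pairs,
\item the sheaves $\omega_{X/T}^{[a]}(bD_1)$ are flat and commute with base change for all $a,b\in\bZ$, and
\item $\omega_{X/T}^{[I]}(ID)$ is the pullback of a line bundle $\la_I$ on $T$.
\end{itemize}
The \emph{Hodge line bundle} is the $\bQ$-line bundle $\la=\frac1I\la_I$.

The klt pairs form an open Deligne--Mumford substack of finite type. Let $\cM^\klt$ be one of its irreducible components and $\cM$ its closure, both with the reduced structure. We assume that $N=\dim\cM^\klt>0$. Let $\cM^\K$ and $\cM^\KSBA$ be the open substacks of $\cM$ on which $(X,(1-\varepsilon)D)$ is K-semistable and $(X,(1+\varepsilon)D)$ is slc, respectively, for $0<\varepsilon\ll1$. The following hold for $\bullet\in\{\K,\KSBA\}$.
\begin{enumerate}
\item[(M1)] There is a good moduli space $\cM^\bullet\to M^\bullet$ with $M^\bullet$ projective. The coarse space $M^\klt$ is a dense open subset of $M^\bullet$ with preimage $\cM^\klt$ \cite[Sections 2.8, 2.10, and 3.4]{BL24}.
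\item[(M2)] The $\bQ$-line bundle $\la$ descends to $M^\bullet$ \cite[Section 14]{ABB}.
\item[(M3)] If $R$ is a DVR essentially of finite type over $\bC$, then an object of $\cM^\bullet$ over its fraction field extends over $R$ after a finite extension of the field \cite[Theorem A.8]{AHLH}.
\end{enumerate}
We write $\oM^\bullet$ for the normalization of $M^\bullet$ and $\partial\subset\oM^\bullet$ for the complement of the preimage of $M^\klt$.

Over a smooth base, $\la$ is the moduli part of the canonical bundle formula \cite[Proposition 14.7]{ABB}. Hence it is semiample on $\oM^\KSBA$ by \cite[Theorem 1.5]{BFMT}. We let $\oM^\CY$ be its ample model and $\partial\subset\oM^\CY$ the image of the boundary. Theorem \ref{t:tangent} will show that $\la$ is big and has the same ample model on $\oM^\K$. When $n=2$, this space is the normalization of the moduli space in \cite[Theorem 1.1]{BL24}, and $\partial$ is the locus of pairs of Type II and III.

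\subsection{Deformations}\label{ss:def}

Let $U\to T=\Spec R$ be flat and of finite type, and let $D_1\subset U$ be a relative Cartier divisor. The divisor defines a morphism $U\to T\times[\bA^1/\bG_m]$. We write $\bL_U$ for its cotangent complex, which lies in degrees $\leq0$. If $f$ is a local equation of $D_1$, then locally
\begin{equation}\label{e:H0}
\mathcal{H}^0(\bL_U)=(\Omega_{U/T}\oplus\cO_U\cdot\delta)/(df-f\delta),
\end{equation}
where the symbol $\delta$ plays the role of $d\log f$.

The group $T^1(U)=\Ext^1(\bL_U,\cO_U)$ classifies first order deformations of $(U,D_1)$ \cite{Ols06}. There is an $R$-linear Kodaira--Spencer map
\[
\kappa\colon\Der_\bC(R)\to T^1(U).
\]
For an ideal $J\subset R$, the image of $\kappa(w)$ in $\Ext^1(\bL_U,\cO_U/J)$ classifies the base change of $(U,D_1)$ along
\begin{equation}\label{e:basechange}
R\to(R/J)[\epsilon],\qquad a\mapsto a+\epsilon w(a).
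\end{equation}
If $R$ is a field, $U$ is normal, and $W\subset U$ is closed of codimension at least two, then the local cohomology sheaves $\mathcal{H}^i_W(\cO_U)$ vanish for $i\leq1$. Therefore
\begin{equation}\label{e:inj}
T^1(U)\to T^1(U\setminus W)\quad\text{is injective.}
\end{equation}
If $U$ and $\Supp D_1$ are smooth over $T$, then $H^1(U,T_{U/T}(-\log D))$ is a subgroup of $T^1(U)$, by the local-to-global spectral sequence. Here and below, $\log D$ refers to the support.

\begin{lem}\label{l:smooth}
The stack $\cM^\all$ is smooth at a klt pair $(X,D)$ if $X$ is smooth or is a surface.
\end{lem}

\begin{proof}
This is the argument of \cite[Section 3]{Hac04}. Let
\[
\fX=\Big[\Spec_X\bigoplus_{a,b\in\bZ}\cO_X(aK_X+bD_1)\Big/\bG_m^2\Big].
\]
It is a Deligne--Mumford stack with coarse space $X$, on which $K_\fX$ and $D_1$ are Cartier. The same construction in families identifies infinitesimal deformations of $(X,D)$ in $\cM^\all$ with flat deformations of $\fX$ together with the line bundle $\cO_\fX(D_1)$ and its section; see \cite{AH11}. The triviality of $\omega^{[I]}(ID)$ is preserved because $H^1(X,\cO_X)=0$. Kawamata--Viehweg vanishing gives $H^2(X,\cO_X)=0$ and $H^1(X,\cO_X(D_1))=0$, so the line bundle and the section lift along any deformation of $\fX$.

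It remains to see that $\fX$ is unobstructed. If $X$ is smooth, then $\fX=X$ and $H^2(X,T_X)=0$ by Nakano vanishing. If $X$ is a surface, then $\fX$ has Du Val singularities. These are isolated hypersurface singularities, so the obstruction space is again $H^2(X,T_X)$. It vanishes by \cite[Proposition 3.1]{HP10} and its proof.
\end{proof}

\subsection{Variations of Hodge structure}

Let $Y$ be a smooth projective variety and $\Sigma$ an snc divisor. Let $V$ be a complex variation of Hodge structure on $Y\setminus\Sigma$ that is a direct summand of the cohomology of a smooth projective family and has unipotent local monodromy. We keep the notation $F^pV$ and $V^{p,q}$ for the canonical extensions to $Y$. They are vector bundles, they commute with pullback, and the Higgs field has logarithmic poles along $\Sigma$. Let $s_\Sigma$ be an equation of $\Sigma$, and set $\ell=-\log|s_\Sigma|^2$ for a smooth metric with $\ell\geq2$. We use the following facts.
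\begin{enumerate}
\item[(H1)] The Hodge norm of a local section of $V^{p,q}$, or of its dual, is locally at most $C\ell^C$ for some constant $C$ \cite{Sch73,CKS86}.
\item[(H2)] The Hodge metric on $\det F^pV$ has semipositive curvature \cite{Gri70}. By (H1) it extends with zero Lelong numbers, and so $\det F^pV$ is nef.
\item[(H3)] Suppose that, near the generic point of a component of $\Sigma$, the family extends to a projective morphism $Z\to T$ with $Z$ smooth and with special fiber $Z_0$ of snc support. Then the higher direct images of $\Omega^p_{Z/T}(\log Z_0)$ are locally free there. When the monodromy is unipotent, they are the canonical extensions of the Hodge bundles \cite{Ste77}, \cite[Section 2]{Kol86}.
\end{enumerate}

\section{Hodge classes and vector fields}\label{s:tangent}

In this section, we show that the second Hodge bundle acts by derivations on the moduli spaces (Theorem \ref{t:tangent}). From now on, we assume that $\cM^\all$ is reduced at the generic point of $\cM$.

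\subsection{Cyclic covers}\label{ss:cover}

Let $R$ be a field or a DVR, essentially of finite type over $\bC$, with fraction field $K$. Let $(X,D=cD_1)\to T=\Spec R$ be a family of slc pairs of relative dimension $n$, not necessarily projective. We assume that the generic fiber is klt, that $D_1$ is $\bQ$-Cartier, and that $\omega^{[I]}_{X/T}(ID)$ has a generator $\sigma$. Let $X_0$ be the closed fiber if $R$ is a DVR, and zero otherwise. Then $X$ is normal and $(X,D+X_0)$ is lc.

Taking an $I$-th root of $\sigma$ defines a possibly disconnected cover of $X$ with group $\mu=\mu_I$. Let $\pi\colon Z\to X$ be a projective equivariant resolution of this cover. Write $Z_0=\pi^*X_0$, and let $E=\sum E_i$ be the horizontal part of $\pi^{-1}(\Supp D)$. We choose $Z$ so that $E+Z_0^\red$ is snc. The root $\Omega=\sigma^{1/I}$ is a rational relative $n$-form on $Z$. The group $\mu$ acts on it through a character $\chi$, and a subscript $\chi$ will denote the corresponding eigenspace. As a rational section of $\Omega^n_{Z/T}(\log Z_0)$, the form $\Omega$ has divisor
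\[
G=K_Z+Z_0^\red-\pi^*(K_X+D+X_0).
\]

\begin{lem}\label{l:G}
The divisor $G$ is effective, $R^i\pi_*\cO_Z(G)=0$ for $i>0$, and $(\pi_*\cO_Z(G))^\mu=\cO_X$.
\end{lem}

\begin{proof}
The coefficients of $G$ are integers. The horizontal ones are greater than $-1$ because the generic fiber is klt, and the vertical ones are nonnegative because $(X,D+X_0)$ is lc. Thus $G\geq0$. Next, $G$ is $\pi$-numerically equivalent to $K_Z+Z_0^\red-\varepsilon Z_0$, and $\pi$ is generically finite. So the higher direct images vanish by Kawamata--Viehweg vanishing.

Finally, suppose that a prime divisor of $Z$ dominates a prime divisor $Q\subset X$ with ramification index $e$. Its coefficient in $G$ is $0$ if $Q$ is vertical and $e(1-\operatorname{coeff}_QD)-1$ otherwise. Both numbers are less than $e$. Hence an invariant section of $\cO_Z(G)$ is a rational function on $X$ without poles.
\end{proof}

Write $\Omega^p_{\log}=\Omega^p_{Z/T}(\log(E+Z_0))$, and let $T_{\log}$ be the dual of $\Omega^1_{\log}$. Contraction with $\Omega$ gives an isomorphism
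\begin{equation}\label{e:contract}
T_{\log}(G)\cong\Omega^{n-1}_{\log}(-E)
\end{equation}
that takes invariant sections to $\chi$-eigensections. There is also an exact sequence
\begin{equation}\label{e:restrict}
0\to\Omega^{n-1}_{\log}(-E)\to\Omega^{n-1}_{Z/T}(\log Z_0)\to\bigoplus_i\Omega^{n-1}_{E_i/T}(\log Z_0|_{E_i})\to0.
\end{equation}

Choose an open set $X^\circ\subset X_K$, with complement of codimension at least two, over which $X_K$ and $\Supp D_K$ are smooth and $\pi$ is finite. Over $X^\circ$, we have $T_{\log}=\pi^*T_{X^\circ/K}(-\log D)$. Moreover, the last term of \eqref{e:restrict} has no $\chi$-part there. Indeed, the inertia group of $E_i$ acts trivially on forms on $E_i$, while it acts nontrivially on $\Omega$ because the coefficients of $D_K$ are not integers. So restriction to $X^\circ$ and \eqref{e:contract} define a map
\[
\res\colon H^1(Z,\Omega^{n-1}_{Z/T}(\log Z_0))_\chi\to H^1(X^\circ,T_{X^\circ/K}(-\log D))\subset T^1(X^\circ).
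\]

The next lemma extends such deformations across the singularities and across the closed fiber.

\begin{lem}\label{l:pushdown}
Let $U\subset X$ be the locus where $D_1$ is Cartier. If $\eta\in H^1(Z,\Omega^{n-1}_{Z/T}(\log Z_0))_\chi$ lifts to $H^1(Z,\Omega^{n-1}_{\log}(-E))_\chi$, then $\res(\eta)$ is the restriction of an element of $T^1(U)$.
\end{lem}

\begin{proof}
Let $Z_U=\pi^{-1}(U)$. By \eqref{e:contract}, a lift of $\eta$ gives an invariant class in $\Ext^1_{Z_U}(\Omega^1_{\log},\cO(G))$. Sending $\delta$ to $d\log\pi^*f$ in \eqref{e:H0} defines a morphism $L\pi^*\bL_U\to\Omega^1_{\log}$ on $Z_U$. Using Lemma \ref{l:G}, we obtain maps
\[
\Ext^1_{Z_U}(\Omega^1_{\log},\cO(G))\to\Ext^1_{Z_U}(L\pi^*\bL_U,\cO(G))=\Ext^1_U(\bL_U,\pi_*\cO(G))\to T^1(U),
\]
the last of which is projection to the $\mu$-invariants. Over $X^\circ$, this composition acts on invariant classes as the identification used to define $\res$.
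\end{proof}

\subsection{The variation of Hodge structure}\label{ss:V}

\begin{defn}
A \emph{good alteration} is a smooth projective variety $Y$ with an snc divisor $\Sigma$ and a family in $\cM^\klt$ over $Y^\circ=Y\setminus\Sigma$ such that
\begin{enumerate}
\item the moduli map extends to generically finite surjections $Y\to M^\K$ and $Y\to M^\KSBA$,
\item $\la_I$ is trivialized on $Y^\circ$, and the resulting cyclic cover has a resolution $Z$ as above with $(Z,E)$ log smooth over $Y^\circ$, and
\item the cohomology of the fibers of $Z\to Y^\circ$ has unipotent local monodromy along $\Sigma$.
\end{enumerate}
\end{defn}

Good alterations exist by resolution of singularities and the monodromy theorem. We may take $\bC(Y)$ to contain any given finite extension of $\bC(M^\klt)$, we may extract any given divisors, and we may shrink $Y^\circ$.

Let $H$ be the $\chi$-part of the $n$-th cohomology of the fibers of $Z\to Y^\circ$. By Lemma \ref{l:G}, the bundle $H^{n,0}$ is spanned by $\Omega$. By Deligne's semisimplicity theorem \cite{Del87}, $H$ is a direct sum of complex variations of Hodge structure with irreducible local systems. Exactly one summand contains $H^{n,0}$, and we call it $V$. Any morphism from $H$ to a variation with no $(n,0)$-part vanishes on $V$. We set
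\[
\Lambda=\mathcal{H}om(V^{n,0},V^{n-1,1})
\]
and write $\theta\colon T_Y(-\log\Sigma)\to\Lambda$ for the Higgs field.

The stalk $V_y$ is spanned by the parallel transports of $H^{n,0}$ from any small ball around $y$. Thus $V$ does not depend on the resolution and is compatible with further alterations. A different trivialization of $\la_I$ gives the same variation after a further alteration. By Griffiths' description of the Higgs field, with a suitable sign convention,
\begin{equation}\label{e:griffiths}
\res(\theta(w)\Omega)=\kappa(w)|_{X^\circ}
\end{equation}
for a tangent vector $w$ at the generic point or at a general closed point of $Y$.

\begin{lem}\label{l:lift}
Let $R$ be the residue field of a point of $Y^\circ$, or the local ring of a component of $\Sigma$ over which the family extends as in Section \ref{ss:cover}. Then every element of $V^{n-1,1}\otimes R$ lifts to $H^1(Z,\Omega^{n-1}_{\log}(-E))_\chi$.
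\end{lem}

\begin{proof}
By (H3), $V^{n-1,1}\otimes R$ is a submodule of $H^1(Z,\Omega^{n-1}_{Z/T}(\log Z_0))_\chi$. The fibers of $E_i$ have dimension $n-1$, so their cohomology has no $(n,0)$-part and $V$ restricts to zero on them. The module $H^1(E_i,\Omega^{n-1}_{E_i/T}(\log Z_0|_{E_i}))$ is torsion free by (H3), so $V^{n-1,1}\otimes R$ maps to zero in it. Now apply \eqref{e:restrict}.
\end{proof}

\subsection{The general pair}

\begin{lem}\label{l:injective}
For general $y\in Y^\circ$, the map $\res$ is injective on $V_y^{n-1,1}$.
\end{lem}

\begin{proof}
Apply Saito's decomposition theorem \cite{Sai88} to $\pi$ over $Y^\circ$, equivariantly for $\mu$. The direct image of the constant Hodge module is the sum of a Hodge module with full strict support and a complex supported where $\pi$ is not finite. After shrinking $Y^\circ$, this decomposition restricts to one of the same kind on each fiber, and it induces a decomposition $H=H_1\oplus H_2$ of variations. Since $\pi_*\omega_Z$ is torsion free and the higher direct images of $\omega_Z$ vanish, $H_2$ has no $(n,0)$-part. Thus $V\subset H_1$.

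Now let $X$ be the fiber over $y$, embed it in a projective space $\bP$, and set $W=X\setminus X^\circ$. Let $(\cQ,F)$ be the $\chi$-part of the filtered right $D_{\bP}$-module underlying the summand with strict support $X$. Recall that $\Gr^F_{-p}\DR$ of the whole direct image is $R\pi_*\Omega_Z^p[n-p]$. So the lowest nonzero step of the filtration is
\[
F_{-n}\cQ=(\pi_*\omega_Z)_\chi\cong\cO_X,
\]
by Lemma \ref{l:G}. Furthermore, $H_{1,y}^{n-1,1}=\bH^0(\bP,C)$, where
\[
C=\big[F_{-n}\cQ\otimes T_\bP\to\Gr^F_{-n+1}\cQ\big]
\]
is placed in degrees $-1$ and $0$. The map $\res$ is restriction to $\bP\setminus W$, so it suffices to prove that $\bH^0_W(\bP,C)=0$.

Since $X$ is normal, $\mathcal{H}^i_W(F_{-n}\cQ)=0$ for $i\leq1$. Hence $H^1_W(F_{-n}\cQ\otimes T_\bP)=0$. Since $\cQ$ has strict support $X$, we also have $\mathcal{H}^0_W(F_{-n+1}\cQ)=0$. Together with the previous vanishing, this gives $H^0_W(\Gr^F_{-n+1}\cQ)=0$. These are the only two groups that contribute to $\bH^0_W(\bP,C)$.
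\end{proof}

\begin{prop}\label{p:generic}
The map $\theta$ is generically an isomorphism.
\end{prop}

\begin{proof}
Let $y\in Y^\circ$ be general, with fiber $(X,D)$. By generic reducedness, $T_yY$ is the space of first order deformations of $(X,D)$ in $\cM^\all$. Since $X$ is $S_2$, such a deformation is determined by its restriction to $X^\circ$. Thus $\theta_y$ is injective by \eqref{e:griffiths}.

Let $\eta\in V_y^{n-1,1}$. We claim that $\res(\eta)$ extends to a deformation of $(X,D)$ in $\cM^\all$. Granting this, $\res(\eta)=\res(\theta(w)\Omega)$ for some $w\in T_yY$, and then $\eta=\theta(w)\Omega$ by Lemma \ref{l:injective}.

A flat extension is unique if it exists, since its structure sheaf is the pushforward of the structure sheaf over $X^\circ$. So we may construct it locally on $X$. Near any point, there is a finite Galois cover $X'\to X$ with group $\Gamma$, \'etale over the smooth locus, on which $K_{X'}$ and the pullback $D_1'$ of $D_1$ are Cartier. The pair $(X',cD_1')$ is klt. Choose a resolution $(Z',E')$ of its cyclic cover that dominates $Z$. By Lemma \ref{l:lift}, $\eta$ lifts to $H^1(Z,\Omega^{n-1}_{\log}(-E))_\chi$. As $E'$ is the reduced preimage of $E$, this lift pulls back to the corresponding group on $Z'$.

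Lemma \ref{l:pushdown} now gives an element of $T^1(X')$ that extends the pullback of $\res(\eta)$. It is $\Gamma$-invariant by \eqref{e:inj}, so it defines an equivariant deformation $(X'_\epsilon,D'_{1,\epsilon})$. The quotient by $\Gamma$ is a flat extension $(X_\epsilon,D_{1,\epsilon})$ of $\res(\eta)$. The sheaf $\omega^{[a]}_{X_\epsilon}(bD_{1,\epsilon})$ is the invariant part of the pushforward of a line bundle on $X'_\epsilon$, so it is flat and commutes with base change. The divisor $D_{1,\epsilon}$ is flat, and hence K-flat \cite[Section 7.1]{Kol23}. Finally, the line bundle $\omega^{[I]}_{X_\epsilon}(ID_\epsilon)$ on the glued deformation is trivial because $H^1(X,\cO_X)=0$. This proves the claim.
\end{proof}

We shrink $Y^\circ$ so that $\theta$ is an isomorphism on it. Through $\theta$, we regard $\Lambda$ as a sheaf of rational vector fields:
\[
T_Y(-\log\Sigma)\subset\Lambda\subset T_Y\otimes\bC(Y).
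\]

\subsection{Degenerations}

\begin{thm}\label{t:tangent}
Let $Y$ be a good alteration, and let $g\colon Y\to M^\bullet$ be the moduli map, where $\bullet\in\{\K,\KSBA\}$.
\begin{enumerate}
\item The identification of $g^*\la$ with $V^{n,0}$ on $Y^\circ$ extends to $Y$.
\item If $\xi$ is a local section of $\Lambda$ and $f$ is a local regular function on $M^\bullet$, then $\xi(g^*f)$ is regular.
\item If $F$ is a component of $\Sigma$ and $g(F)$ meets $M^\klt$, then $\det\theta$ vanishes along $F$.
\end{enumerate}
\end{thm}

\begin{proof}
It suffices to check each statement at the generic point of a component $F$ of $\Sigma$. Since the canonical extensions commute with pullback, we may replace $Y$ with a further good alteration and $F$ with a divisor dominating it. Let $R=\cO_{Y,F}$, with uniformizer $t$. By (M3), we may assume that the family extends to a family $(X,D)\to T=\Spec R$ in $\cM^\bullet$. After adjoining an $I$-th root of an element of $K$, we may assume that the cyclic cover is defined by a generator $\sigma$ of $\omega_{X/T}^{[I]}(ID)$. We are then in the setting of Section \ref{ss:cover}.

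By Lemma \ref{l:G}, $H^0(Z,\Omega^n_{Z/T}(\log Z_0))_\chi=R\cdot\Omega$. So $\Omega$ generates $V^{n,0}$ at $F$ by (H3), which proves (1).

For (2), let $\xi\in\Lambda\otimes R$, and choose $k$ so that $w=t^k\xi$ lies in $\Der_\bC(R)$. Let $U\subset X$ be the locus where $D_1$ is Cartier. By Lemmas \ref{l:pushdown} and \ref{l:lift}, there is an element $\rho\in T^1(U)$ that restricts to $\res(\theta(\xi)\Omega)$. By \eqref{e:griffiths} and \eqref{e:inj}, the classes $\kappa(w)$ and $t^k\rho$ agree on the generic fiber of $U$. Their difference is therefore killed by a power of $t$. After increasing $k$, we have
\[
\kappa(w)=t^k\rho\quad\text{in } T^1(U).
\]
Hence the base change of $(U,D_1)$ along \eqref{e:basechange}, with $J=(t^k)$, is a trivial deformation. The closed fiber $X_0$ is $S_2$, and $X_0\setminus U$ has codimension at least two in it. So the structure sheaf of a flat deformation of $X_0$ over an Artin ring is the pushforward of its restriction to $U$. A relative Mumford divisor is also determined on $U$. Thus the trivialization extends to $X$. It follows that the two morphisms
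\[
\Spec(R/t^k)[\epsilon]\to\cM^\bullet
\]
defined by $w$ and by the zero derivation are isomorphic, and so their compositions with $\cM^\bullet\to M^\bullet$ are equal. This says that $w(g^*f)\in(t^k)$, that is, $\xi(g^*f)\in R$.

For (3), the closed fiber is klt by (M1). By inversion of adjunction, $(X,D+X_0)$ is plt. Therefore the components of $Z_0$ that do not appear in $G$ are pairwise disjoint, since blowing up an intersection would give an exceptional lc place. Spread the family out over a neighborhood of a general point of $F$. In local coordinates with $t=\prod_{i\leq m}z_i^{b_i}$, the form $\Omega$ vanishes on all but at most one of the divisors $z_i=0$, say on those with $2\leq i\leq m$. Thus, on each nearby fiber, $\Omega$ is a uniformly bounded multiple of $dz_2\wedge\cdots\wedge dz_{n+1}$. This shows that the Hodge norm of $\Omega$ stays bounded as $t\to0$.

Let $\cN$ be the logarithm of the monodromy around $F$. By Schmid's estimates, $\|\Omega\|^2$ grows like $(-\log|t|)^j$, where $j$ is the largest integer with $\cN^j\Omega|_F\neq0$ \cite{Sch73,Wan97}. Hence $\cN\Omega|_F=0$. Since the residue of the Higgs field is induced by a multiple of $\cN$, the section $\theta(t\partial_t)$ vanishes along $F$.
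\end{proof}

The curvature of the Hodge metric on $V^{n,0}$ is the Weil--Petersson form, given up to a constant by
\begin{equation}\label{e:WP}
\omega_\WP(\xi,\overline\xi)=\|\theta(\xi)\Omega\|^2/\|\Omega\|^2.
\end{equation}
It is positive on $Y^\circ$, so $V^{n,0}$ is big. By Theorem \ref{t:tangent}.1, $\la$ is big on both $\oM^\K$ and $\oM^\KSBA$, and its two pullbacks to $Y$ agree. This gives the birational morphisms \eqref{e:wall}.

\section{The canonical class}\label{s:canonical}

In this section, we construct the generalized sub-pairs and bound their coefficients on the klt locus.

For a good alteration $Y$, define
\[
\Delta_Y=\Sigma-\operatorname{div}(\det\theta)\qquad\text{and}\qquad P_Y=\det F^{n-1}V.
\]
The divisor $\Delta_Y$ is supported on $\Sigma$, and its coefficients are integers that are at most one. By construction,
\begin{equation}\label{e:det}
(\det\Lambda)^{-1}=\omega_Y(\Delta_Y)
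\end{equation}
as sheaves of rational $N$-forms. The bundle $V^{n-1,1}$ has rank $N$ by Proposition \ref{p:generic}. So Theorem \ref{t:tangent}.1 gives $\det\Lambda\sim_\bQ P_Y-(N+1)g^*\la$, and hence
\begin{equation}\label{e:formula}
K_Y+\Delta_Y+P_Y\sim_\bQ(N+1)g^*\la.
\end{equation}

\begin{prop}\label{p:pair}
The spaces in \eqref{e:wall} carry crepant generalized lc sub-pairs $(\oM,\Delta,P)$ with $K_{\oM}+\Delta+P\sim_\bQ(N+1)\la$. For a suitable good alteration $Y$, the non-klt locus of each is the image of the union of the components of $\Delta_Y$ with coefficient one.
\end{prop}

\begin{proof}
Choose $Y$ so that $\bC(Y)/\bC(M^\klt)$ is Galois and its group $\Gamma$ acts on $(Y,\Sigma)$. For $\gamma\in\Gamma$, the family over $Y^\circ$ and its pullback by $\gamma$ have the same moduli map, so they become isomorphic on a further good alteration. By Section \ref{ss:V}, the sheaves $\Lambda$ and $\gamma^*\Lambda$ pull back to the same sheaf of rational vector fields there. Thus $\Lambda$ is $\Gamma$-invariant, and by \eqref{e:det} so is $\Delta_Y$.

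Let $q\colon Y\to M'=Y/\Gamma$ be the quotient. The variety $M'$ is $\bQ$-factorial and maps birationally to each space in \eqref{e:wall}. Since $\Delta_Y$ is invariant, there is a $\bQ$-divisor $\Delta'$ with
\begin{equation}\label{e:crepant}
K_Y+\Delta_Y=q^*(K_{M'}+\Delta').
\end{equation}
Set $P'=(N+1)\la-K_{M'}-\Delta'$. Then $q^*P'\sim_\bQ P_Y$ by \eqref{e:formula}, so $P'$ is nef by (H2). Pushing forward $\Delta'$ and $P'$ defines the three generalized sub-pairs. The sub-pair $(Y,\Delta_Y)$ is snc with coefficients at most one, and log discrepancies are multiplied by ramification indices under $q$ \cite[2.42]{Kol13}. This proves log canonicity and the description of the non-klt locus.
\end{proof}

\begin{prop}\label{p:effective}
Let $F$ be a prime divisor on $\oM^\K$ or $\oM^\KSBA$ that is not contained in $\partial$ and is not cuspidal. Then its coefficient in $\Delta$ is nonnegative.
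\end{prop}

\begin{proof}
The normalization morphism is unramified at the generic point of $F$. So there are local regular functions $f_1,\ldots,f_N$ on $M^\klt$ such that $df_1\wedge\cdots\wedge df_N$ generates the canonical sheaf of the normalization at that point. Let $F_Y\subset Y$ be a prime divisor dominating $F$, with ramification index $e$. The pullback of this form vanishes to order $e-1$ along $F_Y$. By Theorem \ref{t:tangent}.2, it is a regular section of $(\det\Lambda)^{-1}$. Thus \eqref{e:det} gives $\operatorname{coeff}_{F_Y}\Delta_Y\geq1-e$. By \eqref{e:crepant},
\[
e(1-\operatorname{coeff}_F\Delta)=1-\operatorname{coeff}_{F_Y}\Delta_Y\leq e.\qedhere
\]
\end{proof}

\section{The non-klt locus}\label{s:nklt}

We now determine the non-klt locus. This will also control the coefficients of $\Delta$ along the boundary.

\begin{thm}\label{t:nklt}
For $\bullet\in\{\K,\KSBA\}$, the non-klt locus of $(\oM^\bullet,\Delta,P)$ equals $\partial$.
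\end{thm}

Let $S\subset\oM^\bullet$ be the non-klt locus, and let $g\colon Y\to\oM^\bullet$ be the alteration in Proposition \ref{p:pair}. Theorem \ref{t:tangent}.3 shows that $S\subset\partial$. For the other inclusion, we study the Hodge metric.

Choose an ample $\bQ$-line bundle $A$ on $M^\bullet$ such that $A+\la$ is also ample. Give $A$ and $A+\la$ Fubini--Study metrics, and let $\omega_A$ and $\omega$ be the pullbacks of their curvature forms to $Y$. Both are semipositive, and $\int_Y\omega^N>0$. The product of the metric on $A$ and the Hodge metric on $\la$ is a second metric on $A+\la$. Comparing the two defines a smooth function $\varphi$ on $Y^\circ$ with
\[
\omega+dd^c\varphi=\omega_A+\omega_\WP.
\]
Locally on $Y$, we have $\varphi=-\log\|\Omega\|^2+O(1)$, where $\Omega$ generates $V^{n,0}$. By (H1),
\begin{equation}\label{e:loglog}
|\varphi|\leq C\log\ell.
\end{equation}
Hence $\varphi$ extends to an $\omega$-psh function on $Y$. We write $\MA(u)$ for the non-pluripolar product $(\omega+dd^cu)^N$, and $\cE$ for the class of $\omega$-psh functions for which it has total mass $\int_Y\omega^N$ \cite{BEGZ}. Fix a smooth volume form $dV$ on $Y$. Write $\Delta_Y=\sum\delta_iF_i$, and let $s_i$ be an equation of $F_i$.

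\begin{lem}\label{l:MA}
The function $\varphi$ lies in $\cE$, and
\[
\MA(\varphi)\leq C\ell^C\prod_i|s_i|^{-2\delta_i}\,dV.
\]
\end{lem}

\begin{proof}
Choose a nonzero section of a multiple of $A+\la$ that vanishes on $g(\Sigma)$. It gives an $\omega$-psh function $\psi_0\leq-2$ with $\ell\leq-C\psi_0$. The Monge--Amp\`ere capacity of $\{\psi_0<-r\}$ is $O(1/r)$ by the Chern--Levine--Nirenberg inequality. By \eqref{e:loglog}, the capacity of $\{\varphi\leq-r\}$ therefore decays exponentially in $r$. For $r\geq1$, the mass of $\MA(\max(\varphi,-r))$ on this set is at most $r^N$ times its capacity, so it tends to zero. This means that $\varphi\in\cE$.

For the inequality, evaluate $\omega_A+\omega_\WP$ on a local frame of $\Lambda$. The form $\omega_A$ is pulled back from a projective embedding of $M^\bullet$, so it is bounded on the frame by Theorem \ref{t:tangent}.2. The form $\omega_\WP$ is at most $C\ell^C$ on the frame by \eqref{e:WP} and (H1). Taking determinants and using \eqref{e:det} gives the claim.
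\end{proof}

\begin{prop}\label{p:bounded}
The function $\varphi$ is locally bounded on $Y\setminus g^{-1}(S)$.
\end{prop}

\begin{proof}
Choose sections $\tau_j$ of a multiple of $A+\la$ on $\oM^\bullet$ whose common zero locus is $S$. For small $\varepsilon>0$, the function $\psi=\varepsilon\log\sum|g^*\tau_j|^2$ is $\frac12\omega$-psh. It has a logarithmic pole along every $F_i$ with $\delta_i=1$, and all other $\delta_i$ are at most zero. So Lemma \ref{l:MA} and \eqref{e:loglog} show that, for $a\gg0$,
\[
e^{a(\psi-\varphi)}\MA(\varphi)=f\,dV\qquad\text{with } f\in L^2(Y).
\]
For a semipositive form of positive volume and a density in $L^2$, the Monge--Amp\`ere equation has a bounded solution \cite{EGZ09}. Thus there are a constant $b>0$ and a bounded $\frac12\omega$-psh function $u$ such that
\[
(\tfrac12\omega+dd^cu)^N=bf\,dV.
\]
After subtracting a constant from $u$, we may assume that $e^{au}\leq b$. The function $v=u+\psi$ is $\omega$-psh and satisfies
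\begin{equation}\label{e:subsolution}
\MA(v)\geq bf\,dV\geq e^{a(v-\varphi)}\MA(\varphi).
\end{equation}

We claim that $v\leq\varphi$. The function $\max(v,\varphi)$ lies in $\cE$ because $\varphi$ does, and its Monge--Amp\`ere measure agrees with $\MA(v)$ on $\{\varphi<v\}$. The comparison principle in $\cE$ \cite[Section 2]{BEGZ} gives
\[
\int_{\{\varphi<v\}}\MA(v)\leq\int_{\{\varphi<v\}}\MA(\varphi).
\]
By \eqref{e:subsolution}, the set $\{\varphi<v\}$ has measure zero for $\MA(\varphi)$. This measure has positive density on $Y^\circ$. So $v\leq\varphi$ almost everywhere, and hence everywhere. Since $v$ is locally bounded away from $g^{-1}(S)$ and $\varphi$ is bounded above, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:nklt}]
It remains to show that every point $x\in\partial$ lies in $S$. Choose a smooth pointed curve $(B,0)\to Y$ that meets $Y^\circ$ and sends $0$ to a point over $x$. By (M3), after a finite base change, the induced family extends over $0$ to a family $(X,D)\to B$ in $\cM^\bullet$. Its closed fiber is not klt by (M1). If $\sigma$ generates $\omega^{[I]}_{X/B}(ID)$ near $X_0$, then
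\[
\varphi(b)=-\log\int_{X_b}|\sigma|^{2/I}+O(1)\qquad\text{as } b\to0.
\]
The integral over $X_0$ diverges, because $(X_0,D_0)$ is not klt. By Fatou's lemma, applied on the smooth locus of $X\setminus\Supp D\to B$, the integral over $X_b$ tends to infinity. Thus $\varphi(b)\to-\infty$, and Proposition \ref{p:bounded} implies that $x\in S$.
\end{proof}

\section{Proofs of the main results}\label{s:proofs}

We now combine the previous two sections.

\begin{proof}[Proof of Theorem \ref{t:higher}]
Proposition \ref{p:pair} gives crepant generalized lc sub-pairs with the required log canonical class. By Theorem \ref{t:nklt}, the non-klt locus is $\partial$ on $\oM^\K$ and $\oM^\KSBA$. The same holds on $\oM^\CY$, since the non-klt locus maps onto the non-klt locus under a crepant morphism.

The only divisorial valuation centered at the generic point of a prime divisor on a normal variety is the order of vanishing along that divisor. So every divisor contained in $\partial$ has coefficient one. By Proposition \ref{p:effective}, the remaining divisors on $\oM^\K$ and $\oM^\KSBA$ have nonnegative coefficient unless they are cuspidal. Pushing forward gives the same statement on $\oM^\CY$.

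If $M^\klt$ is regular or nodal in codimension one, then there are no cuspidal divisors, and so $\Delta\geq0$. The proof of Corollary \ref{c:main} below uses only the conclusions of Theorem \ref{t:main}, so it applies as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Lemma \ref{l:smooth}, $\cM^\all$ is smooth along $\cM^\klt$. Hence it is reduced at the generic point of $\cM$, and $M^\klt$ is normal. Theorem \ref{t:higher} now applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
The underlying variety of a generalized lc pair is Du Bois, and so is any union of its lc centers \cite[Theorem 1.6]{LX23}. This gives (1).

For (2), let $h\colon M''\to\oM^\CY$ be a log resolution on which the nef part descends, and write $K_{M''}+\Delta''+P''$ for the pullback of $K_{\oM^\CY}+\Delta+P$. Then
\[
h^*L-\lfloor\Delta''\rfloor-(K_{M''}+\{\Delta''\})\equiv P''+(k-N-1)h^*\la
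\]
is nef and big. By the absolute and relative forms of Kawamata--Viehweg vanishing, the sheaf $L\otimes h_*\cO_{M''}(-\lfloor\Delta''\rfloor)$ has no higher cohomology. The negative part of $\Delta''$ is exceptional because $\Delta\geq0$. The coefficients of $\Delta''$ are at most one, and the components with coefficient one have image $\partial$. Therefore $h_*\cO_{M''}(-\lfloor\Delta''\rfloor)=\cI_\partial$. This proves the vanishing for $L\otimes\cI_\partial$, and hence the extension of sections. Since $L-(K_{\oM^\CY}+\Delta+P)$ is ample, the vanishing for $L$ is the Kodaira vanishing theorem for generalized lc pairs \cite{CLX}.

For (3), a boundary divisor has coefficient one in $\Delta$. By generalized adjunction \cite[Section 4]{BZ16}, its normalization carries a generalized lc pair whose log canonical class is the pullback of $(N+1)\la$. This class is $\bQ$-linearly trivial when the divisor maps to a point of $\oM^\CY$.
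\end{proof}

\end{document}
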